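\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\title{Semidecidability of the homeomorphism problem\\ for finite simplicial complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem*{definition*}{Definition}
\theoremstyle{remark}
\newtheorem{fact}{Fact}[section]
\newtheorem{question}{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\interior}{\operatorname{int}}
\newcommand{\E}{\mathcal{E}}
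\newcommand{\Hc}{\mathcal{H}}

\begin{document}
\maketitle

\begin{abstract}
By a theorem of Markov, no algorithm decides whether two finite simplicial complexes are homeomorphic. It does not tell how hard the problem is. Homeomorphic complexes need not have isomorphic subdivisions, so a homeomorphism has no evident finite description, and it has been asked whether the positive instances can be enumerated at all.

We prove that they can. The homeomorphism problem for finite simplicial complexes, with no bound on the dimension, is therefore equivalent to the halting problem. We also prove that homeomorphic complexes are computably homeomorphic, and that a computable homeomorphism can be found from the two complexes. The proof follows a strategy that Amir and Hoyrup used to study computable type: the problem is reduced to local cones, where a witness at one scale can be copied to all the smaller scales. The topological tools are the torus trick and approximation theorems for manifolds.
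\end{abstract}

\section{Introduction}
A finite simplicial complex is described by a finite list of simplices, so it can be given to an algorithm. The \textbf{homeomorphism problem} asks whether the realizations of two given complexes are homeomorphic. Markov \cite{Markov} reduced the halting problem to it, using triangulated $4$-manifolds.

Upper bounds are a different matter. A problem is \textbf{semidecidable} if some algorithm halts exactly on its positive instances. Piecewise linear (PL) homeomorphism is semidecidable, since one can search for isomorphic subdivisions, and so is homotopy equivalence, by simplicial approximation. Such a search does not find homeomorphisms, because the Hauptvermutung is false: there are homeomorphic complexes that are not PL homeomorphic \cite{Milnor,KS}. A homeomorphism may not even preserve the set of PL singular points, as shown by the double suspension theorem \cite{Cannon,Edwards}. Salo \cite{Salo} asked whether the homeomorphism problem is nevertheless semidecidable. Positive results are known in special cases:
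\begin{itemize}
\item The problem is decidable for $2$-dimensional complexes \cite{OWW}, for closed oriented $3$-manifolds \cite{Kuperberg} and for closed simply connected manifolds of dimension at least $5$ \cite{NW},
\item It is semidecidable for $3$-dimensional complexes, which satisfy the Hauptvermutung \cite{EBrown}.
\end{itemize}
For arbitrary complexes of dimension $4$ or more, we know of no published bound better than the obvious one, $\Sigma^1_1$. Recent work on the Borel complexity of classifying manifolds and complexes \cite{BS,IW} addresses a different question, as there are only countably many finite complexes.

Our starting point is the work of Amir and Hoyrup \cite{AH} on the complexes whose semicomputable copies are all computable. Two ideas drive their proofs. The first is that the existence of an arbitrary continuous map can be detected by an algorithm, provided that approximate solutions can be corrected into exact ones. The second is that a complex is locally a cone, and a cone can be shrunk into itself, so that a single witness yields witnesses at every scale with computable bounds. We apply both ideas to homeomorphisms. The correction step, which in \cite{AH} is an extension property of absolute neighborhood retracts, becomes an effective form of Siebenmann's deformation theorem \cite{SiebDef}. The rescaling step shows that a homeomorphism near a singular stratum can be certified by maps that avoid this stratum, which makes an induction possible.

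\subparagraph{The results.}
The induction needs a statement about partially defined maps. A \textbf{partial homeomorphism} from $X$ to $Y$ is a homeomorphism from an open subset of $X$ onto an open subset of $Y$.

\begin{definition*}
A \textbf{test} is a finite list of pairs $(K,O)$ of semialgebraic sets, with $K\subseteq X$ compact and $O\subseteq Y$ open. It is \textbf{feasible} if some partial homeomorphism is defined on each $K$ and sends it into the corresponding $O$.
\end{definition*}

Our main result, Theorem \ref{thm_main}, says that feasibility is semidecidable, uniformly in $X$ and $Y$. It answers Salo's question (Theorem \ref{thm_homeo}).

\begin{theorem*}
The homeomorphism problem for finite simplicial complexes is semidecidable, hence $\Sigma^0_1$-complete.
\end{theorem*}

It also shows that the Hauptvermutung becomes true when PL maps are replaced by computable maps (Theorem \ref{thm_computable}).

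\begin{theorem*}
Given two homeomorphic finite simplicial complexes, one can compute a homeomorphism between them. Every homeomorphism between them is a uniform limit of computable ones.
\end{theorem*}

The algorithm contains one rational constant, independent of the input, which comes from a theorem about the $4$-sphere. We prove that a suitable constant exists but do not give its value.

Section \ref{sec_prelim} fixes the setting and lists the results from topology that we use without proof. Section \ref{sec_main} divides the main theorem into several statements, explains why each one holds, and assembles them. Section \ref{sec_appli} contains the applications and Section \ref{sec_open} two questions. The complete proofs of the intermediate statements are in the appendix.

\section{Preliminaries}\label{sec_prelim}

\subsection{Spaces and cones}
Semialgebraic sets and maps always have real algebraic coefficients, so they are finite objects, and semialgebraic maps are assumed continuous. A \textbf{space} is a locally compact semialgebraic set. We identify a finite simplicial complex with its standard realization, and a torus with a product of polygons, with its flat metric.

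We use the following standard properties \cite{BPR,BCR}. First-order statements about semialgebraic objects are decidable, and so is connectedness. In particular, moduli of continuity on compact sets can be computed. Spaces are triangulable. A continuous map from a compact space to a space can be approximated by semialgebraic maps, and any two good enough approximations are joined by a small semialgebraic homotopy.

We write $C^\epsilon$ for the closed $\epsilon$-neighborhood of $C$. Whenever we say that a partial map satisfies an inequality on a set, we mean in particular that it is defined there.

\subparagraph{Models.}
For a finite simplicial complex $L$, possibly empty, let $cL=\{0\}\cup\{tz:t>0,z\in L\}$ be its open cone. The number $t$ is the \textbf{height} of the point $tz$. One has $cL\times cF=c(L*F)$, where $L*F$ is the join.

\begin{definition}
A \textbf{model} is a space $\R^i\times cL$, and its \textbf{axis} is $\R^i\times\{0\}$. A \textbf{chart} of a space $X$ is a semialgebraic open embedding of a model in $X$. A point has \textbf{level at least $j$} if it lies on the axis of a chart with $i\geq j$.
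\end{definition}

We use the maximum norm $|\cdot|$ on $\R^i$, the $\ell^1$ distance on $cL$ and the maximum distance on products. A point of an open $i$-simplex has level at least $i$: the chart is the open star of the simplex, and $L$ is its link. So every point of a space has level at least $0$, and no point of an $n$-dimensional space has level at least $n+1$. The points of $\R^i\times cL$ outside the axis have level at least $i+1$.

\subsection{Topology}
A map $f:\Sph^4\to\Sph^4$ is a \textbf{$\delta$-equivalence} if there are a map $f'$, a homotopy from $ff'$ to the identity whose tracks have diameter less than $\delta$, and a homotopy from $f'f$ to the identity whose tracks have $f$-images of diameter less than $\delta$. A proper map between manifolds is \textbf{cell-like} if each fiber is non-empty and can be contracted inside each of its neighborhoods.

\begin{fact}\label{fact}
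In these statements, manifolds have no boundary.
\begin{enumerate}[(a)]
\item A partial homeomorphism of $\R^k$ agrees near any point of its domain with a homeomorphism of $\R^k$ (by the generalized Schoenflies theorem \cite{MBrown}).
\item If $k\neq4$, every homeomorphism of $\R^k$ is a limit of PL homeomorphisms, uniformly on compact sets (\cite{Moise} for $k\leq3$, and \cite{Connell,Bing,Kirby} for $k\geq5$).
\item For every $\epsilon>0$ there is $\delta>0$ such that every $\delta$-equivalence of $\Sph^4$ is $\epsilon$-close to a homeomorphism (the $\alpha$-approximation theorem of \cite{CF}, extended to dimension $4$ in \cite{FW}).
\item If $i\geq1$ and $L\neq\emptyset$, then $\R^i\times cL$ is a topological manifold if and only if $L$ is a homology manifold with the homology of a sphere of its dimension \cite{Cannon,Edwards}. This condition is decidable, by computing the homology of $L$ and of its links.
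\item A topological manifold of dimension at least $5$ has a PL structure if its Kirby--Siebenmann class in $H^4(\,\cdot\,;\Z/2)$ is zero. This class is natural under local homeomorphisms \cite{KS}.
\item A cell-like map between topological manifolds of the same dimension $k\geq5$ is a uniform limit of homeomorphisms \cite{SiebCE}.
\end{enumerate}
\end{fact}

\section{Feasibility is semidecidable}\label{sec_main}

\begin{definition}
Let $X,Y$ be spaces. A \textbf{test} consists of $X$, $Y$ and finitely many pairs $(K,O)$ of semialgebraic sets, with $K\subseteq X$ compact and $O\subseteq Y$ open. A partial homeomorphism $h$ from $X$ to $Y$ \textbf{passes} the test if for each pair, $h$ is defined on $K$ and $h(K)\subseteq O$. The test is \textbf{feasible} if such an $h$ exists.
\end{definition}

\begin{theorem}[The main theorem]\label{thm_main}
The set of feasible tests is computably enumerable (c.e.).
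\end{theorem}

We will reach all the feasible tests by treating larger and larger classes of maps.

\begin{definition}
A class $\E$ of partial homeomorphisms, between varying spaces, is \textbf{recognizable} if some c.e.\ set of feasible tests contains every test passed by a member of $\E$. A class of pairs $(h,p)$ is \textbf{recognizable near $p$} if some recognizable class contains, for each pair, the restriction of $h$ to a neighborhood of $p$.
\end{definition}

Fix $n$. Let $\Hc_j$ be the class of partial homeomorphisms between spaces of dimension at most $n$ whose domain and image consist of points of level at least $j$. We show by downward induction that $\Hc_j$ is recognizable. All the statements of this section are uniform: the enumeration in the conclusion is obtained effectively from $n$, $j$ and the enumeration in the hypothesis.

\subsection{Certificates}
An \textbf{open condition} on partial homeomorphisms $\varphi_1,\ldots,\varphi_r$ is a c.e.\ disjunction of conditions of the form ``each $\varphi_l$ passes the test $\tau_l$''. A finite conjunction of open conditions is an open condition.

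\begin{lemma}\label{lem_open}
Let $\Phi$ be a composition of the maps $\varphi_l$, their inverses and semialgebraic maps. Let $K$ be compact and $G$ be open, both semialgebraic. Then ``$\Phi$ is defined on $K$ and the graph of $\Phi|_K$ lies in $G$'' is an open condition.
\end{lemma}
\begin{proof}
By cutting $K$ into small pieces, it is enough to treat the condition $\Phi(K)\subseteq O$. One has $\Phi_2\Phi_1(K)\subseteq O$ if and only if $\Phi_1(K)\subseteq\interior K'$ and $\Phi_2(K')\subseteq O$ for some compact semialgebraic $K'$. So only the condition $\varphi^{-1}(K)\subseteq O$ remains.

It holds if and only if there are a compact $D\subseteq O$, connected compact sets $P_1,\ldots,P_r$ covering $K$ and points $x_l\in D$, all semialgebraic, such that $\varphi$ is defined on $D$, the image of the frontier of $D$ misses each $P_l$, and $\varphi(x_l)\in\interior P_l$. These objects exist if the condition holds, because spaces are locally connected. Conversely, they make $P_l\cap\varphi(D)$ non-empty, closed and open in $P_l$, so $K\subseteq\varphi(D)$.
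\end{proof}

To prove that a class is recognizable, we describe \textbf{certificates} for a test $\tau$. A certificate consists of finite data, subject to decidable requirements, and an open condition computed from these data. We check two properties:
\begin{itemize}
\item \emph{Soundness:} if some partial homeomorphisms satisfy the condition, then $\tau$ is feasible,
\item \emph{Completeness:} if a member of the class passes $\tau$, then $\tau$ has a certificate whose condition is satisfied by maps from a class already known to be recognizable.
\end{itemize}
We then enumerate $\tau$ as soon as, for some certificate, all the tests in one term of the disjunction have been enumerated.

\begin{lemma}\label{lem_closure}
The class of semialgebraic partial homeomorphisms is recognizable. If $\E$ is recognizable, then so are the classes of restrictions, inverses and compositions of its members, and the class of products $h\times\id_Z$ with $h\in\E$ and $Z$ a space.
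\end{lemma}
\begin{proof}
Semialgebraic maps can be searched for. A test passed by a restriction of $h$ is passed by $h$. Inverses and compositions are handled by Lemma \ref{lem_open}. Finally, $\varphi\times\id_Z$ sends $K$ into $O$ if and only if $K$ is covered by finitely many compact products $K_1\times K_2$, each with an open set $O_1$ such that $\varphi(K_1)\subseteq O_1$ and $O_1\times K_2\subseteq O$. This is an open condition.
\end{proof}

\subsection{Recognizability is a local property}
The next result corrects approximate solutions. It is Siebenmann's theorem \cite{SiebDef}, which extends that of Edwards and Kirby \cite{EK} for manifolds. Our only addition is that $\delta$ can be computed. Since this is essential for us, we go through the proof in Appendix \ref{app_cutoff}.

\begin{theorem}\label{thm_cutoff}
Let $B\subseteq U$ and $A\subseteq A'$ be semialgebraic subsets of a space $X$, with $B$ compact, $A$ closed and $U,A'$ open. From these data and a rational $\epsilon>0$ one can compute $\delta>0$ with the following property.

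Let $h$ be a partial homeomorphism of $X$ with domain $U$, which moves points by less than $\delta$ and is the identity on $U\cap A'$. Then some homeomorphism $\hat h$ of $X$ moves points by less than $\epsilon$, agrees with $h$ on $B$ and is the identity outside a compact subset of $U\setminus A$.
\end{theorem}

When $A$ and $A'$ are not mentioned, they are empty. We use the theorem to glue maps that almost agree, in the manner of Cheeger and Kister \cite{CK}.

\begin{proposition}\label{prop_local}
If $\E$ is recognizable, then so is the class of partial homeomorphisms that agree near each point of their domain with a member of $\E$.
\end{proposition}
\begin{proof}
A test only involves a compact part of the domain. By iterating, it is therefore enough to treat the maps $h$ with domain $U_1\cup U_2$ whose restrictions to the open sets $U_1$ and $U_2$ are in a recognizable class.

A certificate for $\tau$ consists of compact sets $C_1,C_2$ whose interiors cover the compact sets of $\tau$, a rational $\epsilon>0$ such that $C_2^{2\epsilon}$ is compact, and a relatively compact open neighborhood $U$ of $B=C_1\cap C_2^{2\epsilon}$. Let $\delta$ be given by Theorem \ref{thm_cutoff}. The open condition on $(\varphi_1,\varphi_2)$ is:
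\begin{itemize}
\item $\varphi_1$ is defined on $C_1$ and $\varphi_2$ is defined on $C_2^\epsilon$,
\item $\varphi_1(K\cap C_1)\subseteq O$ and $\varphi_2((K\cap C_2)^\epsilon)\subseteq O$ for each $(K,O)$ in $\tau$,
\item $g=\varphi_2^{-1}\varphi_1$ moves the points of $\overline U$ by less than $\delta$,
\item $\varphi_1(\{x\in C_1:d(x,C_2)\geq2\epsilon\})$ is disjoint from $\varphi_2(C_2^\epsilon)$.
\end{itemize}
If $h$ passes $\tau$, choose $C_l\subseteq U_l$, then $\epsilon$ small, then $\overline U\subseteq U_1\cap U_2$. The two restrictions of $h$ satisfy the condition.

Conversely, assume that it is satisfied and let $\hat g$ be given by Theorem \ref{thm_cutoff}. The maps $\varphi_1$ on $\interior C_1$ and $\varphi_2\hat g$ on $\interior C_2$ agree on the overlap. They define a continuous open map sending each $K$ into $O$. If $\varphi_1(x_1)=\varphi_2\hat g(x_2)$ with $x_l\in C_l$, then the last item gives $x_1\in B$, so $\varphi_2\hat g(x_1)=\varphi_2\hat g(x_2)$ and $x_1=x_2$. The map is injective, so $\tau$ is feasible.
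\end{proof}

\subsection{Maps that fix the axis of a cone}
\begin{proposition}\label{prop_cone}
Assume that $\Hc_{j+1}$ is recognizable. Consider the pairs $(h,p)$ where $h$ is a partial homeomorphism between models $\R^i\times cL$ and $\R^i\times cL'$ of dimension at most $n$, with $i\geq j$, which fixes the points of the axis in its domain, and $p$ is one of these points. This class is recognizable near $p$.
\end{proposition}
\begin{proof}[Idea of the proof]
Remove a thin tube around the axis. What remains of $h$ belongs to $\Hc_{j+1}$. Any map that resembles it can be modified so as to extend across the tube: we take a piece of the map next to the tube, make it periodic, and fill the tube with smaller and smaller copies of that piece. The details are in Appendix \ref{app_cone}.
\end{proof}

\subsection{Cones that are manifolds}
The axis of a model may have no topological meaning. For instance, if $L$ is the Poincar\'e homology sphere then $\R\times cL$ is a manifold, in which the axis is a wild line. The next two results deal with this situation.

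\begin{proposition}\label{prop_euclid}
The class of all partial homeomorphisms of the spaces $\R^k$, $k\geq0$, is recognizable.
\end{proposition}
\begin{proof}[Idea of the proof]
If $k\neq4$, we search for PL maps. If $k=4$, we use Fact \ref{fact}(c) for one value of $\epsilon$, apply it to each cube of a fine grid after rescaling, and glue. The details are in Appendix \ref{app_euclid}.
\end{proof}

\begin{proposition}\label{prop_manifold}
Assume that $\Hc_{j+1}$ is recognizable. Consider the pairs $(\psi,p)$ where $S=\R^i\times cL$ is a topological manifold of dimension $k\leq n$, with $i\geq j$, $\psi$ is a partial homeomorphism from $S$ to $\R^k$, and $p$ is a point of the axis with $\psi(p)=0$. This class is recognizable near $p$.
\end{proposition}
\begin{proof}[Idea of the proof]
In the main case, $S/\Z^i$ is homeomorphic to a PL manifold $M$. The certificate describes such a homeomorphism away from the axis, together with a self-map of $M$ that imitates the multiplication by $2$ in $S$. Both are described by members of $\Hc_{j+1}$. Iterating the self-map carries the homeomorphism closer and closer to the axis. The limit may fail to be injective, but it is cell-like, which is enough by Fact \ref{fact}(f). The details are in Appendix \ref{app_manifold}.
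\end{proof}

\subsection{Proof of Theorem \ref{thm_main}}
We factor an arbitrary partial homeomorphism, locally, into maps of the previous kinds. The argument uses the intrinsic stratification of a polyhedron (see \cite{King}), and we prove the little that we need about it.

The class $\Hc_{n+1}$ only contains empty maps, so it is recognizable. Assume that $\Hc_{j+1}$ is recognizable. By Proposition \ref{prop_local}, it suffices to show that the pairs $(h,p)$, with $h\in\Hc_j$ and $p$ in its domain, are recognizable near $p$. Using charts and Lemma \ref{lem_closure}, we can assume that $h$ goes from $X=\R^i\times cL$ to $Y=\R^{i'}\times cL'$, where $i,i'\geq j$, and that $p$ and $h(p)$ lie on the axes.

For a point $q$ of a space, let $\iota(q)$ be the largest $k$ such that, for some finite complex $F$, a \emph{topological} open embedding of $\R^k\times cF$ sends the origin to $q$. This number is preserved by partial homeomorphisms. Let $k=\iota(p)$ and let $\chi:\R^k\times cF\to X$ be such an embedding for $p$, with image in the domain of $h$. In $\R^k\times cF$ one has $\iota=k$ on the axis, by translation, and $\iota>k$ elsewhere. So near $p$, the set
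\[S=\{q\in X:\iota(q)=k\}\]
coincides with $\chi(\R^k\times\{0\})$. In particular it is closed near $p$, and is a $k$-manifold near $p$. Now $S$ is invariant under dilations and under translations along the axis of $X$, so both properties hold everywhere. Moreover, $\iota$ is constant on the product of $\R^i$ with the cone over an open simplex of $L$, tip removed. It follows that $S=\R^i\times cL_0$ for a subcomplex $L_0$ of $L$.

Let $\psi$ be the inverse of $x\mapsto\chi(x,0)$. It is a partial homeomorphism from $S$ to $\R^k$, to which Proposition \ref{prop_manifold} applies. Let
\[\theta=\chi\circ(\psi\times\id_{cF}).\]
It is a partial homeomorphism from $S\times cF=\R^i\times c(L_0*F)$ to $X$ which sends $(q,0)$ to $q$. So it fixes the axis, and Proposition \ref{prop_cone} applies to it.

Do the same in $Y$, with the embedding $h\chi$ in place of $\chi$, to obtain $\psi'$ and $\theta'$. Near $p$,
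\[h=\theta'\circ(\psi'^{-1}\psi\times\id_{cF})\circ\theta^{-1},\]
and Lemma \ref{lem_closure} completes the induction step. Thus $\Hc_0$ is recognizable, uniformly in $n$. It contains all the partial homeomorphisms between spaces of dimension at most $n$, which proves the theorem.\qed

\section{Applications}\label{sec_appli}

\subsection{The homeomorphism problem}
\begin{theorem}\label{thm_homeo}
The set of pairs of homeomorphic finite simplicial complexes is $\Sigma^0_1$-complete.
\end{theorem}
\begin{proof}
By Theorem \ref{thm_main}, one can semidecide whether an open condition is satisfiable. By Lemma \ref{lem_open}, ``$\varphi$ is defined on $X$ and $\varphi^{-1}$ is defined on $Y$'' is an open condition. Hardness is Markov's theorem \cite{Markov}.
\end{proof}

The result extends to the pairs studied in \cite{AH}. This covers the topological equivalence of PL knots in any dimension, locally flat or not.

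\begin{corollary}
One can semidecide whether two simplicial pairs $(X,A)$ and $(Y,B)$, where the subcomplexes $A$ and $B$ have empty interior, are homeomorphic.
\end{corollary}
\begin{proof}
Let $\Delta$ be a simplex of dimension larger than those of $X$ and $Y$. Let $X^*$ be obtained by attaching $A\times\Delta$ to $X$ along $A\times\{v\}$, for a vertex $v$, and define $Y^*$ likewise. The points of $X^*$ of local dimension less than $\dim\Delta$ form the set $X\setminus A$, whose closure is $X$. So the pairs are homeomorphic if and only if $X^*$ and $Y^*$ are.
\end{proof}

\subsection{A computable Hauptvermutung}
A map between finite complexes is \textbf{computable} if an algorithm produces, on input $l$, a semialgebraic map within $2^{-l}$ of it.

\begin{theorem}\label{thm_computable}
Given homeomorphic finite simplicial complexes $X$ and $Y$, one can compute a sequence of homeomorphisms from $X$ to $Y$, together with their inverses, which is dense among all such homeomorphisms.
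\end{theorem}
\begin{proof}
For semialgebraic maps $f:X\to Y$ and $f':Y\to X$, let $C(f,f',l)$ be the open condition ``$d(\varphi,f)<2^{-l}$ on $X$ and $d(\varphi^{-1},f')<2^{-l}$ on $Y$''. For each $l$, every homeomorphism satisfies one of them. Start from a satisfiable condition $C(f_l,f'_l,l)$. For $m=l+1,l+2,\ldots$, search for $f_m,f'_m$ such that $C(f_m,f'_m,m)$ is satisfiable together with all the previous conditions, say by $\varphi_m$. The sequences $\varphi_m$ and $\varphi_m^{-1}$ converge uniformly, so their limits are inverse to each other, and they are computed by $f_m$ and $f'_m$. The limit of $\varphi_m$ is within $2^{1-l}$ of every homeomorphism satisfying the first condition. Let that first condition range over all the satisfiable ones.
\end{proof}

\section{Open questions}\label{sec_open}
The only step that does not give an explicit procedure is the choice of $\delta_0$ in Appendix \ref{app_euclid}.
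\begin{question}
What is an explicit value of $\delta$, as a function of $\epsilon$, in Fact \ref{fact}(c)?
\end{question}
Lemma \ref{lem_open} and Theorem \ref{thm_cutoff} both depend on our embeddings being open.
\begin{question}
Can one semidecide whether a finite simplicial complex embeds topologically in another one?
\end{question}

\begin{thebibliography}{99}
\bibitem{Salo} V.~Salo. Is homeomorphism of simplicial complexes semidecidable? Question on MathOverflow.
\end{thebibliography}

\newpage
\appendix

\section{Proof of Theorem \ref{thm_cutoff}}\label{app_cutoff}

\subsection{Making a map periodic}
We need a quantitative form of Edwards' wrapping construction \cite{EK,SiebDef}, a variant of Kirby's torus trick \cite{Kirby}. Let $E,E'$ be topological spaces with continuous maps to a metric space $Z$. A partial homeomorphism from $E\times\R^q$ to $E'\times\R^q$ is \textbf{$\eta$-controlled over} $V\subseteq Z\times\R^q$ if its domain and its image contain all the points lying over $V$, and it changes the position in $Z\times\R^q$ by less than $\eta$. For an open set $W\subseteq Z$, let $W_r=\{z:d(z,Z\setminus W)>r\}$, with $Z_r=Z$.

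\begin{lemma}\label{lem_wrap}
Let $\lambda=10^{4q}$ and $\lambda\eta<1/2$. If $h$ is $\eta$-controlled over $W\times(-10,10)^q$, then there is a map $H$, $\lambda\eta$-controlled over $W_{\lambda\eta}\times\R^q$, which commutes with the translations by $8\Z^q$ and agrees with $h$ over $W_{\lambda\eta}\times(-2,2)^q$. If $E=E'$, $e$ lies over $W_{\lambda\eta}$ and $h$ is the identity on $\{e\}\times(-10,10)^q$, then $H$ is the identity on $\{e\}\times\R^q$.
\end{lemma}
\begin{proof}
First let $q=1$, with coordinate $s$. We only use control over $W\times(-9,9)$. Define two homeomorphisms of $\R$, affine on the intervals where they are not specified:
\begin{itemize}
\item $\omega$ is the identity outside $(-7,7)$, and $\omega(s)=s+8$ on $[-5,-3]$,
\item $\kappa$ is the identity outside $(-8,3)$, and $\kappa(-7)=5/2$.
\end{itemize}
Let them act on the coordinate $s$, and put
\[H=\kappa\,\omega\,h\,\omega^{-1}h^{-1}\kappa^{-1}h\qquad\text{over }W_{3\eta}\times(-9/2,9/2).\]
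All the intermediate points lie over $W\times(-9,9)$, so $H$ is a partial homeomorphism. Replacing $h$ by the identity gives the identity, and $\kappa^{-1},\omega^{-1},\omega,\kappa$ have Lipschitz constants $20,5,5,21/2$. So $H$ changes positions by less than $10^4\eta$.

If $s<2$, then $\omega^{-1}$ and $\omega$ are applied at points with $s<-7$, so $H=h$. If $7/2<s<9/2$, then $\kappa^{-1}$ and $\kappa$ act trivially, so $H=\omega h\omega^{-1}$ is the translate of $h$ by $8$. Hence $H$ extends periodically over $W_{3\eta}\times\R$. Two points with the same image have $s$-coordinates less than $1$ apart, so they lie over a common translate of $(-9/2,9/2)$ and are equal. Reading the formula backwards shows that the image contains every point over $W_{6\eta}\times[-4,4]$, hence over $W_{6\eta}\times\R$. The last assertion is clear from the formula.

For general $q$, apply this to each coordinate in turn, including the other coordinates in $E$, $E'$ and $Z$. The formula preserves the periodicity already obtained. Each step multiplies the control by $10^4$, and the total loss of margin is less than $\lambda\eta<1$.
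\end{proof}

\subsection{Handles}
Fix a bound $n$ on the dimension. Let $D(m)$ be the statement of Theorem \ref{thm_cutoff} restricted to the sets $B$ whose points have level at least $m$. The statement $D(n+1)$ is trivial and we want $D(0)$. Assume $D(m+1)$.

\begin{lemma}\label{lem_handle}
Let $k+q\geq m$ and write $(x,y,z)$ for the points of a model $\R^k\times\R^q\times cL$ of dimension at most $n$. From the model and $\epsilon$ one can compute $\delta$ with the following property. Let $h$ be a partial homeomorphism with domain $\{|x|<2,|y|<20,t<20\}$, which moves points by less than $\delta$ and is the identity where $|x|\geq1$. Then some homeomorphism $\hat h$ of the model moves points by less than $\epsilon$, agrees with $h$ on $\{|x|<2,|y|<1,t<1\}$ and is the identity outside $\{|x|\leq3/2,|y|\leq3,t\leq4\}$.
\end{lemma}
\begin{proof}
We take $\delta$ small enough for all the maps below to move points by less than $1/4$. Extend $h$ by the identity to all values of $x$. Its image meets the connected set $\{|y|<10,t<10\}$ in a non-empty, open and closed subset, so it contains that set. Apply Lemma \ref{lem_wrap} with $E=E'=Z=\R^k\times cL$ and pass to the quotient
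\[P=\R^k\times(\R^q/8\Z^q)\times cL.\]
We get a partial homeomorphism $h_1$ of $P$, defined where $t<9$, which moves points by less than $10^{4q}\delta$ and is the identity where $|x|\geq1$.

The points of $P$ with $t>0$ have level at least $m+1$. Apply $D(m+1)$ to $h_1$ with
\[B=\{|x|\leq2,\ 7/2\leq t\leq9/2\},\quad U=\{3<t<5\},\quad A=\{|x|\geq3/2\},\quad A'=\{|x|>1\}.\]
Let $h_2$ be $\hat h_1^{-1}h_1$ where $t\leq4$, and the identity elsewhere. It is an open embedding of $P$ in itself, equal to the identity outside a compact set. Since $P$ is connected, it is a homeomorphism. Let $h_3$ be its lift to the model that is close to the identity. It agrees with $h$ where $|y|<2$ and $t<2$, and it is the identity outside $\Sigma=\{|x|\leq3/2,t\leq4\}$.

It remains to make the support compact. Let $\gamma$ be the identity where $|y|\leq2$, and
\[\gamma(x,y,z)=\Big(\frac{2x}{|y|},\ \Big(3-\frac2{|y|}\Big)\frac y{|y|},\ \frac{2z}{|y|}\Big)\qquad\text{where }|y|\geq2.\]
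It is a homeomorphism from the model onto $\{|y|<3\}$. On $\Sigma$ it is Lipschitz with an absolute constant, and the images of unit balls of $\Sigma$ have diameters tending to $0$ as $|y|\to\infty$. Therefore $\gamma h_3\gamma^{-1}$ and its inverse extend continuously by the identity. Let $\hat h$ be this extension. Its displacement is at most a fixed multiple of that of $h_2$, so $\delta$ can be computed from $\epsilon$ with one call to $D(m+1)$.
\end{proof}

\subsection{The induction step}
We prove $D(m)$. First, the conclusion passes to unions. Let $B=B_1\cup B_2$, let $B_1^+\subseteq U$ be a small compact neighborhood of $B_1$ and let $A_1\subseteq A'$ be a closed neighborhood of $A$. Solve the problem for $h$ and $(B_1^+,A_1,A')$, obtaining $g_1$. Then solve it for $g_1^{-1}h$ and $(B_2,\ A\cup B_1,\ \interior A_1\cup\interior B_1^+)$, obtaining $g_2$. The map $g_1g_2$ is a solution for $B$.

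By searching, we write $B$ as a finite union of compact sets, each inside a chart whose axis has dimension at least $m$. We may shrink $U$, and charts and their inverses have computable moduli of continuity on compact sets. So we can assume that $X=\R^i\times cL$ with $i\geq m$.

Take a cubical grid on the axis, and consider the cubes that meet $B$, with all their faces. Choose the grid so fine that each of these faces lies in $U$, and either lies in $A'$ or misses $A$. Let $Z_0$ be the union of $A$ and of the faces contained in $A'$. List the other faces as $\sigma_1,\ldots,\sigma_r$, by increasing dimension, and let $Z_l=Z_0\cup\sigma_1\cup\dots\cup\sigma_l$. We define open sets $G_l\supseteq Z_l$, independent of $h$, and maps $h_l$ on $U$ that are the identity on $U\cap G_l$. Start with $G_0=A'$ and $h_0=h$.

The face $\sigma=\sigma_{l+1}$ meets $Z_l$ exactly in its boundary. Let $k=\dim\sigma$ and $q=i-k$. Choose semialgebraic coordinates on $X$ in which $\sigma=\{|x|\leq2,y=0,t=0\}$ and the part of $\sigma$ where $|x|\geq1$ lies in $G_l$. Then rescale $y$ and $z$ so that the box $\{|x|\leq2,|y|\leq20,t\leq20\}$ lies in $U$, its part $|x|\geq1$ lies in $G_l$, and its part $|x|\leq3/2$ misses $Z_l$. Lemma \ref{lem_handle} gives $\hat h_l$, and we put
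\begin{align*}
h_{l+1}&=\hat h_l^{-1}h_l,\\
G_{l+1}&=\big(G_l\setminus\{|x|\leq3/2,|y|\leq3,t\leq4\}\big)\cup\{|x|<2,|y|<1,t<1\}.
\end{align*}

Finally, let $A_2\subseteq G_r$ be a closed neighborhood of $Z_r$. The compact set $B\setminus\interior A_2$ misses the axis, so $D(m+1)$ applies to $h_r$ and $(B\setminus\interior A_2,A_2,G_r)$, and gives $\hat h_r$. The map $\hat h=\hat h_0\hat h_1\cdots\hat h_r$ agrees with $h$ on $B$ and is the identity outside a compact subset of $U\setminus A$. All the sets and coordinates are semialgebraic and were found without reference to $h$, so $\delta$ is computed from $\epsilon$ by going backwards through the steps.\qed

\section{Proof of Proposition \ref{prop_cone}}\label{app_cone}
The passage from a periodic homeomorphism to a homeomorphism of cones is a classical use of the torus trick (see \cite{KS}). We show that what it requires is an open condition.

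If $L$ is empty then $h$ is the identity, so assume that it is not. Apply the same translation and dilation to both models. We can then assume that $p$ lies in $D_0=\{|x|<1,t<1\}$ and that $h$ is defined on $D=\{|x|\leq11,t\leq1\}$. Since $h$ is injective and fixes the axis, we can also assume that the points of $D$ outside the axis are sent outside the axis. We recognize $h|_{D_0}$. Let $\tau$ be a test whose compact sets lie in $D_0$, and let $\lambda=10^{4(i+1)}$.

\subparagraph{Certificate.}
The data are a rational $\eta>0$ with $\lambda\eta<1/2$ and increasing semialgebraic homeomorphisms $\alpha,\alpha':(0,\infty)\to\R$ with $\alpha(1)>11$. We use the coordinate $s=\alpha(t)$ in the source and $s=\alpha'(t)$ in the target, with $s=-\infty$ on the axes. The complements of the axes become $\R^{i+1}\times L$ and $\R^{i+1}\times L'$. We require:
\begin{enumerate}
\item[(0)] If $(K,O)$ is in $\tau$ and a point of $K$ has coordinates $(x,s)$ with $s\leq1$, then $O$ contains all the points with coordinates $(x',s')$ such that $|x'-x|\leq2\lambda\eta$ and $s'\leq2$.
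\end{enumerate}
The open condition on $\varphi$ is:
\begin{enumerate}[(1)]
\item The map $\varphi$ on $[-11,11]^{i+1}\times L$ and the map $\varphi^{-1}$ on $[-10,10]^{i+1}\times L'$ change $(x,s)$ by less than $\eta$,
\item $\varphi$ is defined on $D\cap\{s\geq0\}$, sends $D\cap\{s\geq1\}$ into $\{s>1/2\}$, and sends $K\cap\{s\geq0\}$ into $O$ for each $(K,O)$ in $\tau$.
\end{enumerate}

\subparagraph{Soundness.}
By (1) and Lemma \ref{lem_wrap}, with $Z$ a point, there is a homeomorphism $\Phi:\R^{i+1}\times L\to\R^{i+1}\times L'$ which changes $(x,s)$ by less than $\lambda\eta$ and agrees with $\varphi$ over $(-2,2)^{i+1}$. Let
\[\mu(s)=\max(1,-s),\qquad\gamma(x,s)=(x/\mu(s),s),\qquad\Psi=\gamma\Phi\gamma^{-1}.\]
If $\Psi$ sends a point with coordinates $(x,s)$ to a point with coordinates $(x',s')$, then
\[|s'-s|<\lambda\eta\qquad\text{and}\qquad|x'-x|\leq\frac{(1+|x|)\lambda\eta}{\mu(s')},\]
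because $\mu$ is $1$-Lipschitz. The same estimates hold for $\Psi^{-1}$. So $\Psi$ extends, by the identity on the axis, to a homeomorphism between the two models.

On $D_0$, use $\Psi$ where $s<1$ and $\varphi$ where $s>0$. The two maps agree on the overlap. The points with $s\leq0$ are sent into $\{s<1/2\}$ and the points with $s\geq1$ into $\{s>1/2\}$, so the resulting map is injective. It is a partial homeomorphism, and it passes $\tau$ by (0) and (2).

\subparagraph{Completeness.}
Assume that $h|_{D_0}$ passes $\tau$. Each $O$ contains the intersection of $K$ with the axis. By compactness there are $\eta$ and $r_0<1$ such that (0) holds whenever $\alpha(r_0),\alpha'(r_0)\geq2$. Decrease $r_0$ so that $h$ changes $x$ by less than $\eta$ on $D\cap\{t\leq r_0\}$. Starting with $r'_0=r_0$, choose alternately $0<r'_l<r'_{l-1}$ and $0<r_l<r_{l-1}$, both rational, such that
\[h(D\cap\{t\geq r_{l-1}\})\subseteq\{t>r'_l\}\qquad\text{and}\qquad h(D\cap\{t\leq r_l\})\subseteq\{t<r'_l\}.\]
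Take $\alpha(r_l)=\alpha'(r'_l)=12-l\eta/3$ for $0\leq l\leq75/\eta$. For $l\geq1$, the map $h$ sends $D\cap\{r_{l+1}\leq t\leq r_l\}$ into $\{r'_{l+2}<t<r'_l\}$. This gives (2) and the first half of (1).

The connected set $\{|x|\leq10,s\leq10\}$ of the target, axis included, meets the image of $\{|x|\leq11,s\leq11\}$ and misses the image of its frontier. So it is contained in that image. The points with $s\leq-11$ are sent into $\{s<-10\}$, and the second half of (1) follows. Conditions (1) and (2) only involve points outside the axes, so they are satisfied by a restriction of $h$ that belongs to $\Hc_{j+1}$.\qed

\section{Proof of Proposition \ref{prop_euclid}}\label{app_euclid}
By Fact \ref{fact}(a) and Proposition \ref{prop_local}, it is enough to recognize the homeomorphisms $h$ of $\R^k$. If $k\neq4$, a test passed by $h$ is passed by a PL homeomorphism, by Fact \ref{fact}(b). Its restriction to a large cube is given by finitely many real parameters, which can be taken algebraic by the Tarski transfer principle. So Lemma \ref{lem_closure} applies.

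Let $k=4$ and $\Sph^4=\R^4\cup\{\infty\}$. For $a\in\Z^4$ let $Q_a(r)=a+[-r,r]^4$.

\begin{lemma}\label{lem_grid}
There is $\epsilon_*>0$ with the following property. Let $\Lambda\subseteq\Z^4$ be finite and $f:\Sph^4\to\Sph^4$ be continuous. Assume that for each $a\in\Lambda$ there is a homeomorphism $g_a$ of $\Sph^4$ such that $|g_a-f|<\epsilon_*$ on $f^{-1}(Q_a(5))\cup g_a^{-1}(Q_a(5))$. Then there is an open embedding $\varphi$ of $\bigcup_{a\in\Lambda}\interior Q_a(1)$ in $\Sph^4$ with $|f\varphi-\id|<1$.
\end{lemma}
\begin{proof}
Number the classes of $\Z^4$ modulo $10$ from $1$ to $N=10^4$, and let $r_l=2-l/N$. Let $\Lambda_l$ be the set of points of $\Lambda$ in the first $l$ classes, and $U_l=\bigcup_{a\in\Lambda_l}\interior Q_a(r_l)$. We build open embeddings $\varphi_l$ of $U_l$ with $|f\varphi_l-\id|<\epsilon_l$, where $\epsilon_0<\dots<\epsilon_N<1/(2N)$ are chosen below. The map $\varphi_0$ is empty.

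For $a\in\Lambda_{l+1}\setminus\Lambda_l$, the map $e_a=g_a\varphi_l$ moves the points of $U=U_l\cap\interior Q_a(3)$ by less than $\epsilon_l+\epsilon_*$. Apply Theorem \ref{thm_cutoff} to it, with
\[B=Q_a(2)\cap\bigcup_{b\in\Lambda_l}Q_b(r_{l+1})\]
and tolerance $\epsilon_{l+1}/2$. Let $\varphi_{l+1}$ be $g_a^{-1}\hat e_a$ on each new cube $\interior Q_a(r_{l+1})$, and $\varphi_l$ on the old cubes of $U_{l+1}$. The new cubes are far from each other and the definitions agree on the overlaps. One has $|f\varphi_{l+1}-\id|<\epsilon_{l+1}$ if $\epsilon_*<\epsilon_{l+1}/2$. Two points with the same image are then less than $1/N$ apart. Either both lie in old cubes, or both lie in $Q_a(2)$ for a new $a$, where $\varphi_{l+1}$ agrees with $g_a^{-1}\hat e_a$. In both cases they are equal.

Up to translation only finitely many pairs $(B,U)$ can occur, whatever $\Lambda$ is. So $\epsilon_N,\ldots,\epsilon_0$ and $\epsilon_*$ can be chosen in this order, independently of $\Lambda$.
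\end{proof}

By Fact \ref{fact}(c), we can fix a rational $\delta_0>0$ such that if $f-a$ is a $\delta_0$-equivalence, then a homeomorphism $g_a$ as in the lemma exists. Here $f-a$ is $f$ followed by the translation by $-a$, which fixes $\infty$, so $\delta_0$ does not depend on $a$.

A certificate for $\tau$ consists of a rational $\rho>0$, a finite set $\Lambda\subseteq\Z^4$, a semialgebraic map $f:\Sph^4\to\Sph^4$, and semialgebraic maps and homotopies showing that $f-a$ is a $\delta_0$-equivalence for each $a\in\Lambda$. We require that for each $(K,O)$ in $\tau$,
\[\rho K\subseteq\bigcup_{a\in\Lambda}\interior Q_a(1)\qquad\text{and}\qquad f^{-1}\big((\rho K)^1\big)\subseteq O.\]
No open condition is needed. Given a certificate, Lemma \ref{lem_grid} provides $\varphi$, and $x\mapsto\varphi(\rho x)$, restricted to the points with finite image, passes $\tau$.

Conversely, let $h$ pass $\tau$. Take $\rho$ so large that $h(K^{2/\rho})\subseteq O$ for each pair, then choose $\Lambda$, and then take $f$ very close to the homeomorphism $\rho h^{-1}$ of $\Sph^4$. Each of the finitely many maps $f-a$ is as close as we wish to a fixed homeomorphism, so it is a $\delta_0$-equivalence with semialgebraic witnesses.\qed

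\section{Proof of Proposition \ref{prop_manifold}}\label{app_manifold}
If $i=0$, identify $\R^k$ with the cone over the boundary of a $k$-simplex and apply Proposition \ref{prop_cone}. If $L$ is empty, apply Proposition \ref{prop_euclid}. If $i\geq1$, $L\neq\emptyset$ and $k\leq4$, then $L$ has dimension at most $2$, so it is a PL sphere by Fact \ref{fact}(d). Hence $S$ is semialgebraically homeomorphic to $\R^k$, and Proposition \ref{prop_euclid} applies again.

We are left with $i\geq1$, $L\neq\emptyset$ and $k\geq5$. By Fact \ref{fact}(d) we can list the models $S$ of this kind that are manifolds. Note that $k\geq j+1$.

Let $N=S/\Z^i$. Multiplication by $2$ induces a covering map $N\to N$, written $q\mapsto2q$. Since $N$ deformation retracts onto a torus, this map induces zero on $H^4(N;\Z/2)$. It also preserves the Kirby--Siebenmann class, so this class vanishes. By Fact \ref{fact}(e), there is a homeomorphism $G$ from $N$ onto a PL manifold. Let $M$ be a compact subpolyhedron of that manifold containing $G(\{t\leq60\})$ in its interior.

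We show that the restrictions of these maps $G^{-1}$ to $G(\{t<1\})$, seen as partial homeomorphisms from $M$ to $N$, form a recognizable class. This is enough. Indeed, near $p$, the map $\psi$ is the composition of the projection $S\to N$, of $G$, and of a partial homeomorphism from $M$ to $\R^k$ that belongs to $\Hc_k\subseteq\Hc_{j+1}$.

\subparagraph{Certificate.}
Let $\tau$ be a test from a compact space $M$ to $N$. The data are a rational $0<\eta<1/10$, a semialgebraic map $w:M\to N$, and the following semialgebraic objects, where $tw$ is the height of $w$:
\begin{itemize}
\item Finitely many open embeddings $\R^k\to M$ covering $\{tw\leq50\}$,
\item A map $\sigma$ from $\{t\leq1\}\subseteq N$ to $M$ with $d(w\sigma,\id)<\eta$, and a homotopy from the inclusion of $\{tw\leq1\}$ in $M$ to $\sigma w$, whose tracks have $w$-images of diameter less than $\eta$.
\end{itemize}
We require that $K\subseteq\{tw\leq2\}$ and $w(K)^{5\eta}\subseteq O$ for each $(K,O)$ in $\tau$. Consider the finite cover of $M$
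\[M_2=\{(q,m)\in N\times M:2q=w(m)\},\]
with its projections $w_2:M_2\to N$ and $\pi:M_2\to M$. Let $\delta<\eta$ be given by Theorem \ref{thm_cutoff} for the space $N$, the sets $B=\{11\leq t\leq19\}$ and $U=\{10<t<20\}$, and the tolerance $\eta$. The open condition concerns partial homeomorphisms $v$ from $N$ to $M$ and $\Theta$ from $M$ to $M_2$:
\begin{enumerate}[(1)]
\item $d(wv,\id)<\eta$ on $\{4\leq t\leq46\}$, and $d(v^{-1},w)<\eta$ on $\{5\leq tw\leq45\}$,
\item $d(w_2\Theta,w)<\eta$ on $\{tw\leq22\}$, and $d(w\Theta^{-1},w_2)<\eta$ on $\{tw_2\leq21\}$,
\item $d(v^{-1}\pi\Theta v(q),2q)<\delta$ for all $q$ in $\{10\leq t\leq20\}$.
\end{enumerate}

\subparagraph{Completeness.}
Assume that the restriction of $G^{-1}$ passes $\tau$. Take $\eta$ small, then $w$ very close to $G^{-1}$ and $\sigma$ very close to $G$. Then $\sigma w$ is close to the inclusion, so the homotopy exists. Let $v=G$. Let $\Theta(m)=(q,m')$, where $m'=G(2G^{-1}(m))$ and $q$ is the solution of $2q=w(m')$ nearest to $G^{-1}(m)$. The inverse of $\Theta$ sends $(q,m')$ to $G(q')$, where $q'$ is the solution of $2q'=G^{-1}(m')$ nearest to $q$. Conditions (1) and (2) hold, and the distance in (3) is zero. We can restrict $v$ to $\{3<t<47\}$ and $\Theta$ to $\{tw<23\}$, and then both belong to $\Hc_{j+1}$.

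\subparagraph{Soundness.}
Let $v,\Theta$ satisfy (1)--(3). We build a cell-like map within $4\eta$ of $w$.

Let $\tilde M$ be the pullback of the covering $S\to N$ by $w$. We keep the same letters for the lifts of our maps. Thus $w:\tilde M\to S$ is proper, and we lift $v$, $\sigma$ and the homotopy so that their estimates still hold. These lifts commute with $\Z^i$. The corresponding cover of $M_2$ is identified with $\tilde M$ by $(q,m)\mapsto(2q,m)$. So $\Theta$ lifts to a partial homeomorphism of $\tilde M$ with domain $\{tw<22\}$, whose image contains $\{tw\leq42\}$, and such that
\begin{equation}\label{eq_theta}
d(w\Theta,2w)<2\eta,\qquad\Theta(m+a)=\Theta(m)+2a\quad\text{for }a\in\Z^i.
\end{equation}

\emph{Step 1: an exact equation.} By (3), the map $g=\frac12v^{-1}\Theta v$ moves the points of $\{10<t<20\}$ by less than $\delta$, and it commutes with $\Z^i$. Apply Theorem \ref{thm_cutoff} in $N$ and lift the result to a homeomorphism $\hat g$ of $S$. Let $u=\hat gv^{-1}$ on $\{5<tw<45\}$. It is a partial homeomorphism with $d(u,w)<2\eta$. If $12<tw(m)<18$, then $\hat g=g$ at $v^{-1}(m)$ and $\hat g$ fixes $v^{-1}\Theta(m)$. Therefore
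\begin{equation}\label{eq_exact}
u\Theta=2u\qquad\text{on }\{12<tw<18\}.
\end{equation}

\emph{Step 2: copying $u$ to all scales.} We define a map $f$ from $\{tw<32\}$ to $S$. If there is a first $l\geq0$ such that $tw(\Theta^lm)>15$, let $f(m)=2^{-l}u(\Theta^lm)$. Otherwise, let $f(m)=\lim_l2^{-l}w(\Theta^lm)$. By \eqref{eq_theta}, consecutive terms of this sequence are less than $2^{-l}\eta$ apart, so the limit exists and $d(f,w)<4\eta$ in both cases. The map $f$ commutes with $\Z^i$. By its definition and \eqref{eq_exact},
\begin{equation}\label{eq_f}
f=u\ \text{ on }\{12<tw<32\},\qquad f\Theta=2f\ \text{ on }\{tw\leq15\}.
\end{equation}

The map $f$ is continuous. Indeed, if $tw(\Theta^lm)$ first exceeds $12$ at time $l$, then $f=2^{-l}u\Theta^l$ near $m$. If it never does, then for every $l$ one has $f=2^{-l}f\Theta^l$ near $m$, which is within $2^{-l}$ of the continuous map $2^{-l}w\Theta^l$. Since $w$ is proper and $d(f,w)<1$, the map $f$ is proper over $\{t<28\}$.

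\emph{Step 3: the fibers.} If $q$ has height in $[14,28]$, then $f^{-1}(q)$ is the single point $v\hat g^{-1}(q)$, by \eqref{eq_f}. If $q$ has height at most $14$, then $\Theta$ sends $f^{-1}(q)$ bijectively onto $f^{-1}(2q)$, by \eqref{eq_theta} and \eqref{eq_f}. So over $\{0<t<28\}$ all the fibers are single points. As the image of a proper map is closed, the fibers over the axis are non-empty.

Let $q$ lie on the axis. The map $w$ sends $f^{-1}(q)$ into the ball $B(q,4\eta)$ of $S$, which is star-shaped around $q$. Deform the inclusion of $f^{-1}(q)$ to $\sigma w$ by the given homotopy, then contract this ball to $q$ and apply $\sigma$. Throughout, $w$ stays within $5\eta$ of $q$. Hence $f^{-1}(q)$ contracts inside $f^{-1}(B(q,1))$. Apply this to the point $2^lq$, and transport the contraction by $\Theta^{-l}$: the fiber $f^{-1}(q)$ contracts inside $f^{-1}(B(q,2^{-l}))$. By properness, these sets form a basis of neighborhoods of the fiber.

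Thus $f$ induces a cell-like map from an open subset of $M$ onto $\{t<28\}\subseteq N$. This open subset contains $\{tw\leq2\}$ and lies in $\{tw\leq50\}$, so it is a $k$-manifold. By Fact \ref{fact}(f), the induced map is $\eta$-close to a homeomorphism. This homeomorphism is $5\eta$-close to $w$, so it passes $\tau$.\qed

\end{document}
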